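\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{rem}[teo]{Remark}

\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dvol}{dvol}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{C}\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\db}{\overline{\partial}}

\title{\bf Essential self-adjointness of the Hodge Laplacian on complex projective varieties and Hermitian complex spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a complex projective variety of pure dimension $n$ with the Fubini--Study metric or, more generally, a compact Hermitian complex space, and let $s$ be the dimension of its singular locus. We prove that the Hodge Laplacian on the compactly supported $k$-forms of the regular part of $X$ is essentially self-adjoint if $|k-n|\geq s+2$, and that its $m$-th power is essentially self-adjoint if $|k-n|\geq s+2m$. The singularities are arbitrary. For all $n$, $s$ and $m$ we give a projective variety on which the conclusion fails in every other degree. We obtain corresponding results for Hodge--Kodaira Laplacians and for the Bochner Laplacian of an arbitrary metric connection.
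\end{abstract}

\tableofcontents

\section*{Introduction}

On a complete Riemannian manifold the Hodge Laplacian and all its powers are essentially self-adjoint on compactly supported forms \cite{Cher}. The regular part of a singular projective variety is incomplete in the Fubini--Study metric. The first question in its spectral theory is therefore whether the Laplacian has just one self-adjoint extension, or whether a boundary condition must be imposed at the singular locus.

For conical, edge and cusp edge metrics the self-adjoint extensions can be studied through model operators, see \cite{Ch2}, \cite{MV}, \cite{GS}, and this covers algebraic curves \cite{BL}. No such model is available for the metric of a general variety. Since \cite{Ch1} and \cite{CGM}, attention has gone mainly to a weaker property, the $L^2$-Stokes theorem $d_{\max}=d_{\min}$. It was proved for functions by Li and Tian \cite{LT} and by Yoshikawa \cite{Yo}, and Bei \cite{Bei} proved its analogue for any metric connection. For forms on varieties with isolated singularities we refer to Ohsawa \cite{Oh}, Pardon and Stern \cite{PS}, and Grieser and Lesch \cite{GL}. These results concern extensions whose domains consist of forms of finite energy, and they do not exclude other extensions. For functions there are also capacity criteria for essential self-adjointness on certain metric measure spaces \cite{HMS}. For forms on a general variety the question has, to our knowledge, remained open even when the singularities are isolated.

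In this paper we determine the degrees in which essential self-adjointness holds regardless of the nature of the singularities. Throughout, $X$ is a compact Hermitian complex space of pure dimension $n$ with nonempty singular locus, and
\[
M:=\reg(X),\qquad s:=\dim_{\C}\sing(X).
\]
Every differential operator is initially defined on smooth sections with compact support in $M$.

The paper is organized as follows. The first section fixes the notation and recalls the tools that we need. In the second section we prove a Hardy inequality for $k$-forms near each stratum of $\sing(X)$, with constant $(|k-n|-s-1)^2$. It comes from an identity of Donnelly--Fefferman type \cite{DF}. Such identities were used to obtain weighted estimates at singular points in \cite{Oh} and \cite{PS}; here the exact value of the constant is essential. In the third section we show that a Hardy constant $(2m-1)^2$ along every stratum implies essential self-adjointness of the $m$-th power. The combination of Hardy inequalities with Agmon estimates is taken from \cite{NN}, see also \cite{CT} and \cite{PRS}. We apply it to one stratum at a time, with cut-off functions that lose nothing in the borderline case. The fourth section contains the main result.

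\begin{teo}\label{main}
Let $m\geq1$. If $|k-n|\geq s+2m$, then the $m$-th power of the Hodge Laplacian $\Delta_k:\Omega^k_c(M)\to\Omega^k_c(M)$ is essentially self-adjoint, and its closure has discrete spectrum. In particular $\Delta_k$ is essentially self-adjoint for $|k-n|\geq s+2$.
\end{teo}

In the same section we treat vector bundles. They need only be defined over $M$.

\begin{teo}\label{bundles}
Let $E$ be a Hermitian vector bundle over $M$ and let $m\geq 1$.
\begin{enumerate}
\item Assume that $E$ is holomorphic and that its curvature operator $[i\Theta(E),\Lambda]$ is bounded from below on $E$-valued $(p,q)$-forms. If $|p+q-n|\geq s+2m$, then the $m$-th power of the Hodge--Kodaira Laplacian on these forms is essentially self-adjoint.
\item Let $\nabla$ be any metric connection on $E$ and let $L$ be a smooth symmetric endomorphism of $E$ which is bounded from below. If $n-s\geq 2m$, then $(\nabla^*\nabla+L)^m$ is essentially self-adjoint.
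\item The scalar Laplacian $\Delta_0$ is essentially self-adjoint if and only if $n-s\geq2$.
\end{enumerate}
\end{teo}

We then derive consequences for $L^2$ harmonic forms, for the $L^2$-Stokes theorem, and for the convergence of heat and wave operators along smooth approximations of $X$. The fifth section shows that the range in Theorem \ref{main} cannot be enlarged.

\begin{teo}\label{sharp}
Let $0\leq s<n$. There is a projective variety $X$ of pure dimension $n$ with $\dim\sing(X)=s$ such that, for the Fubini--Study metric, for all $m\geq 1$ and for all $0\leq k\leq 2n$, the operator $\Delta_k^m$ is essentially self-adjoint if and only if $|k-n|\geq s+2m$. If $s\leq n-2$, then $X$ can be chosen irreducible and normal.
\end{teo}

For $s=0$ this variety is a cone, on which the $L^2$-Stokes theorem holds in all degrees by \cite{Ch1}. Thus essential self-adjointness does not follow from the $L^2$-Stokes theorem. In the degrees $|k-n|\leq s+1$ the answer for an individual variety depends on its singularities, see Remark \ref{both}, and we do not classify the varieties for which it is positive.

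\section{Background material}

A \emph{Hermitian complex space} is a reduced complex space $X$ with a Hermitian metric $g$ on $M=\reg(X)$ having the following property: every point of $X$ has a neighbourhood which is a closed analytic subset of an open set $G\subset\C^N$, and on which $g$ is induced by a smooth Hermitian metric on $G$. We write $\omega$ for the fundamental form of either metric. Thus $\omega=i\sum\theta_j\wedge\overline\theta_j$ in an orthonormal frame of $(1,0)$-forms, and $|d\varphi|^2=2|\partial\varphi|^2$ for real $\varphi$. The symbols $\langle\ ,\ \rangle$ and $\|\ \|$ refer to $L^2(M)$, and a star denotes the formal adjoint. We denote by $\Lip(X)$ the algebra of continuous real functions on $X$ which are locally Lipschitz on $M$ and have bounded differential.

Put $\Sigma_0:=\sing(X)$ and $\Sigma_{i+1}:=\sing(\Sigma_i)$, each with its reduced structure. These sets are empty for large $i$. Let $x\in\Sigma_i\setminus\Sigma_{i+1}$. In a small chart $G$ around $x$, the set $\Sigma_i$ is a complex submanifold of dimension at most $s$. Choose a small neighbourhood $S$ of $x$ in $\Sigma_i$ and a small $R>0$. The normal exponential map of $G$ identifies the normal vectors over $S$ of length less than $2R$ with an open set $T\subset G$ such that $T\cap\Sigma_i=S$. We take $T$ relatively compact in a larger set of the same kind and call it a \emph{tube at $x$}. Let $r:T\to[0,2R)$ be the length of the normal vector and let $\pi:T\to S$ be its foot point. The function $r^2$ is smooth. By the Gauss lemma we have on $T\setminus S$, in the ambient metric,
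\begin{equation}\label{gauss}
|dr|=1,\qquad dr\perp d(\psi_0\circ\pi)\quad\text{for all }\psi_0\in C^\infty(S).
\end{equation}

We will use the following standard criterion.

\begin{prop}\label{crit}
Let $P$ be a symmetric differential operator on $M$, and let $b\in\mathbb R$ satisfy $P+b\geq1$. Then $P^m$ is essentially self-adjoint if and only if $(P+b)^mu=0$ has no nonzero distributional solution $u\in L^2$.
\end{prop}

\begin{proof}
Let $F$ be the Friedrichs extension of $P$. Since $F^m$ is a self-adjoint extension of $P^m$, essential self-adjointness means that $C_c^\infty$ is dense in the domain of $F^m$ for the graph norm. This norm is equivalent to $\|(F+b)^m\cdot\|$, and $(F+b)^m$ is onto. Hence the condition is that $(P+b)^mC^\infty_c$ be dense in $L^2$.
\end{proof}

\begin{defi}
A first order differential operator $A$ between Hermitian bundles over $M$ is \emph{admissible} if $\|Au\|\geq\|u\|$ for all $u\in C_c^\infty$ and if, for real functions $f$,
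\[
A(fu)=fAu+\sigma(df)u\qquad\text{with}\qquad|\sigma(df)u|=|df|\,|u|.
\]
We then write $P:=A^*A$, which is elliptic, and we denote by $\HH\subset L^2$ the completion of $C_c^\infty$ for the norm $\|Au\|$.
\end{defi}

Lipschitz sections with compact support in $M$ belong to $\HH$, by mollification. It follows that multiplication by any $f\in\Lip(X)$ is bounded on $\HH$. We say that a smooth section $v$ over $M$ is \emph{regular at $x\in X$} if $fv\in\HH$ for some $f\in\Lip(X)$ equal to $1$ near $x$. Every smooth section is regular at the points of $M$.

\begin{prop}\label{parts}
Let $A$ be admissible and let $f\in\Lip(X)$. Let $v,w$ be smooth sections which are regular at all points of $\supp f$, and assume that $Pv$ is square integrable on $\supp f$. Then $fw\in\HH$ and
\begin{align}
\langle Av,A(fw)\rangle&=\langle Pv,fw\rangle,\label{ibp}\\
\|A(fv)\|^2&=\re\langle Pv,f^2v\rangle+\big\||df|\,v\big\|^2.\label{agmon}
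\end{align}
\end{prop}

\begin{proof}
Choose finitely many $f_l\in\Lip(X)$ with $f_lw\in\HH$ such that the interiors of the sets $\{f_l=1\}$ cover $\supp f$. Then $\eta:=1-\prod(1-f_l)$ equals $1$ near $\supp f$, and $\eta w\in\HH$. Hence $fw=f\eta w\in\HH$. The same argument applied to $v$ shows that $Av$ is square integrable on $\supp f$.

Let $w_j\in C_c^\infty$ converge to $\eta w$ in $\HH$. Formula \eqref{ibp} holds with $w_j$ in place of $w$, and both sides pass to the limit. Finally \eqref{agmon} follows from \eqref{ibp} and from the pointwise identity $|A(fv)|^2=\re(Av,A(f^2v))+|df|^2|v|^2$.
\end{proof}

We end this section with the Hermitian form of the Bochner--Kodaira--Nakano identity, see \cite[Ch.~VII, \S1]{Dem}. Let $(E,h)$ be a holomorphic Hermitian bundle over $M$, with Chern connection $D'+D''$ and curvature $\Theta(E)$. Let $\Box:=D''D''^*+D''^*D''$ be the Hodge--Kodaira Laplacian and let $\Lambda$ be the adjoint of $\omega\wedge$. Using graded commutators, put
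\[
\tau:=[\Lambda,\partial\omega],\qquad D'_\tau:=D'+\tau,\qquad
Z_\omega:=\big[\Lambda,[\Lambda,\tfrac i2\partial\db\omega]\big]-[\partial\omega,(\partial\omega)^*].
\]
Then
\begin{equation}\label{comm}
[\Lambda,D']=i(D''^*+\overline\tau^*),
\end{equation}
and every compactly supported smooth $E$-valued form $u$ satisfies
\begin{equation}\label{bkn}
\|D''u\|^2+\|D''^*u\|^2=\|D'_\tau u\|^2+\|D'^*_\tau u\|^2+\big\langle([i\Theta(E),\Lambda]+Z_\omega)u,u\big\rangle.
\end{equation}
The forms $\partial\omega$ and $\partial\db\omega$ are locally restrictions of smooth ambient forms. Therefore $\tau$ and $Z_\omega$ are bounded bundle maps on $M$. They vanish in the K\"ahler case.

\section{Hardy inequalities near the singular locus}

In this section $T$ is a tube at a singular point of $X$.

\subsection{The complex Hessian of the distance}

For a real $(1,1)$-form $\beta$, let $|\beta|_1$ be the sum of the absolute values of its eigenvalues with respect to $\omega$. This is the trace norm of the associated Hermitian endomorphism. In particular it is a norm, and it does not increase under restriction to a complex subspace.

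If $\beta=i\sum b_j\theta_j\wedge\overline\theta_j$ in an orthonormal frame, then $[\beta,\Lambda]$ multiplies $\theta_I\wedge\overline\theta_J$ by $\sum_{j\in I}b_j+\sum_{j\in J}b_j-\sum_jb_j$, see \cite[Ch.~VI, \S5]{Dem}. Each $b_j$ occurs with coefficient $-1$, $0$ or $1$. Hence on the $k$-forms of $M$ we have
\begin{equation}\label{linalg}
[\omega,\Lambda]=k-n,\qquad -|\beta|_1\leq[\beta,\Lambda]\leq|\beta|_1.
\end{equation}

\begin{prop}\label{hessian}
There is a constant $C$ such that on $T\cap M$
\[
r^2\,i\partial\db\log r=\omega-\beta\qquad\text{with}\qquad|\beta|_1\leq s+1+Cr.
\]
\end{prop}

\begin{proof}
It suffices to prove this in the ambient set $T\setminus S$. There $\beta=\beta'+\beta''$, where
\[
\beta':=\omega-\tfrac12\,i\partial\db r^2,\qquad\beta'':=2i\,\partial r\wedge\db r.
\]
The form $\beta''$ is semipositive, with trace $2|\partial r|^2=1$. The form $\beta'$ is smooth near the closure of $T$. At a point of $S$ the real Hessian of $r^2/2$ is the orthogonal projection onto the normal space of $S$, which is a complex subspace. So at such a point $\beta'$ corresponds to the orthogonal projection onto $TS$, and $|\beta'|_1=\dim S\leq s$. Since $|\beta'|_1$ is a Lipschitz function, $|\beta'|_1\leq s+Cr$ on $T$.
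\end{proof}

Note that the estimate involves neither the curvature of $M$ nor the position of its tangent spaces relative to $S$.

\subsection{The inequality for forms and sections}

For an $E$-valued $k$-form $u$ and a real function $\varphi$ we set
\begin{align*}
\mathbf Du&:=\big(D''u,\ D''^*u,\ D'_\tau u,\ D'^*_\tau u\big),\\
\mathbf c_\varphi u&:=\big(\db\varphi\wedge u,\ (\db\varphi\wedge)^*u,\ \partial\varphi\wedge u,\ (\partial\varphi\wedge)^*u\big).
\end{align*}
Both take values in the orthogonal sum of four copies of the bundle of $E$-valued forms, and $|\mathbf c_\varphi u|=|d\varphi|\,|u|$.

\begin{prop}\label{hardy}
Let $0<a\leq|k-n|-s-1$, and let $\mathbf B$ be a bounded bundle map with the same source and target as $\mathbf D$. There is a constant $C$ such that
\[
\|\mathbf Du+\mathbf Bu\|^2\geq a^2\int_M\frac{1-Cr}{r^2}\,|u|^2\dvol_g
\]
for every smooth $E$-valued $k$-form $u$ with compact support in $T\cap M$.
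\end{prop}

\begin{proof}
Let $\varphi$ be a smooth real function on $T\cap M$ and let $t\in\mathbb R$. Apply \eqref{bkn} to the bundle metric $he^{-t\varphi}$ and to the form $e^{t\varphi/2}u$. The result is \eqref{bkn} for $h$ and $u$, with $D''$, $D'_\tau$ and $\Theta(E)$ replaced by
\[
D''+\tfrac t2\,\db\varphi\wedge,\qquad D'_\tau-\tfrac t2\,\partial\varphi\wedge,\qquad\Theta(E)+t\,\partial\db\varphi.
\]
Comparing the coefficients of $t$ gives
\begin{equation}\label{df}
\re\langle\mathbf Du,\mathbf c_\varphi u\rangle=\big\langle[i\partial\db\varphi,\Lambda]u,u\big\rangle.
\end{equation}
Take $\varphi=\pm a\log r$, with the sign of $k-n$. Then $|d\varphi|\leq a/r$ on $M$. By \eqref{linalg} and Prop.~\ref{hessian} we have $[i\partial\db\varphi,\Lambda]\geq a(a-Cr)r^{-2}$ on $k$-forms. Therefore
\begin{align*}
\|\mathbf Du+\mathbf Bu\|^2&\geq2\re\langle\mathbf Du+\mathbf Bu,\mathbf c_\varphi u\rangle-\|\mathbf c_\varphi u\|^2\\
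&\geq\int_M\frac{2a(a-Cr)-2ar\sup|\mathbf B|-a^2}{r^2}\,|u|^2\dvol_g,
\end{align*}
which is the assertion with a larger constant $C$.
\end{proof}

\begin{defi}
An admissible operator $A$ has \emph{property $(H_a)$} if at every singular point there are a tube $T$ and a constant $C>0$ such that
\begin{equation}\label{Ha}
\|Au\|^2\geq a^2\int_M\frac{1-Cr}{r^2}\,|u|^2\dvol_g\qquad\text{for all }u\in C_c^\infty(T\cap M).
\end{equation}
\end{defi}

\begin{cor}\label{three}
Let $a>0$. The following operators are admissible and have property $(H_a)$.
\begin{enumerate}
\item $Au=(du,d^*u,u)$ on $k$-forms, if $a\leq|k-n|-s-1$. Here $P=\Delta_k+1$.
\item $Au=(\sqrt2D''u,\sqrt2D''^*u,u)$ on $E$-valued $(p,q)$-forms, if $a\leq|p+q-n|-s-1$ and $[i\Theta(E),\Lambda]$ is bounded from below on these forms. Here $P=2\Box+1$.
\item $Au=(\nabla u,(L+b)^{1/2}u)$, if $a\leq n-s-1$, $\nabla$ is a metric connection, and $L+b\geq1$. Here $P=\nabla^*\nabla+L+b$.
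\end{enumerate}
\end{cor}

\begin{proof}
Admissibility is clear from the principal symbols. Since $r$ is bounded on $T$, an error of the form $C'\|u\|^2$ in \eqref{Ha} can be absorbed by increasing $C$.

For the first operator take $E$ trivial. The commutator $[\Lambda,\partial]$ anticommutes with $\partial$, so \eqref{comm} gives $\partial\db^*+\db^*\partial=-\partial\overline\tau^*-\overline\tau^*\partial$. Expanding the squares we find
\begin{align*}
\|du\|^2+\|d^*u\|^2={}&\|\db u\|^2+\|\db^*u\|^2+\|\partial u-\overline\tau u\|^2+\|\partial^*u-\overline\tau^*u\|^2\\
&-\|\overline\tau u\|^2-\|\overline\tau^*u\|^2.
\end{align*}
The first four terms add up to $\|\mathbf Du+\mathbf Bu\|^2$ with $\mathbf Bu=(0,0,-(\tau+\overline\tau)u,-(\tau+\overline\tau)^*u)$. So Prop.~\ref{hardy} applies.

For the second operator, \eqref{bkn} and the curvature assumption give $\|\mathbf Du\|^2\leq2\langle\Box u,u\rangle+C'\|u\|^2$. We use Prop.~\ref{hardy} with $\mathbf B=0$.

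For the third operator we pass to functions by Kato's inequality $|d|u||\leq|\nabla u|$, as is done for the Sobolev inequality in \cite{Bei}. The function $|u|$ is Lipschitz with compact support, so by mollification it satisfies the inequality just proved for $k=0$.
\end{proof}

\section{Some general results}

In this section $A$ is an admissible operator and $P=A^*A$. We begin with an interior estimate for the intermediate powers of $P$.

\begin{prop}\label{interior}
Let $u\in L^2$ be a smooth solution of $P^mu=0$, and put $u_j:=P^ju$. Let $w\in\Lip(X)$ satisfy $w\geq0$ and $|dw|\leq1$, and assume that all the $u_j$ are regular on $\supp w$. Then $\|w^{2j}u_j\|\leq C_m\|u\|$ for $1\leq j\leq m$, where $C_m$ depends only on $m$.
\end{prop}

\begin{proof}
Put $b_0:=\|u\|$, $b_{2j}:=\|w^{2j}u_j\|$ for $1\leq j\leq m$, and $b_{2j+1}:=\|w^{2j+1}Au_j\|$ for $0\leq j<m$. These numbers are finite and $b_{2m}=0$. By \eqref{ibp},
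\[
\langle Au_j,A(w^{4j+2}u_j)\rangle=\langle u_{j+1},w^{4j+2}u_j\rangle,\qquad
\langle Au_{j-1},A(w^{4j}u_j)\rangle=\langle u_j,w^{4j}u_j\rangle,
\]
where $j\geq0$ in the first formula and $j\geq1$ in the second. The Leibniz rule and the Cauchy--Schwarz inequality turn them into
\[
b_l^2\leq b_{l-1}(b_{l+1}+2l\,b_l),\qquad1\leq l\leq2m-1.
\]
If $b_{l+1}\leq Cb_l$, this gives $b_l\leq(C+2l)b_{l-1}$. The result follows by descending induction on $l$.
\end{proof}

Assume now that $A$ has property $(H_a)$. Inequality \eqref{Ha} remains true when the tube is made smaller, so we may assume that $r\leq\frac12$ and $Cr\leq\frac12$ on $T$. Put
\[
\varrho(r):=re^{-Cr},\qquad\kappa(r):=\frac{\varrho'(r)}{\varrho(r)}=\frac{1-Cr}{r}\geq\frac1{2r}.
\]
Then $\kappa^2\leq(1-Cr)r^{-2}$. By approximation and Fatou's lemma,
\begin{equation}\label{Hb}
\|A(fv)\|\geq a\|\kappa fv\|
\end{equation}
whenever $v\in\HH$ and $f\in\Lip(X)$ is supported in $T$. By the proof of Prop.~\ref{parts}, this also holds if $v$ is smooth and regular on $\supp f$.

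The next proposition removes one stratum.

\begin{prop}\label{remove}
Let $A$ have property $(H_a)$, let $x\in\Sigma_i\setminus\Sigma_{i+1}$, and let $b$ be an integer with $0\leq b\leq a-1$. Let $v$ be a smooth section which is regular on $X\setminus\Sigma_i$. If $Pv$ and $r^bv$ are square integrable near $x$, then $v$ is regular at $x$.
\end{prop}

\begin{proof}
Shrink the tube so that $Pv$ and $r^bv$ are square integrable on $T\cap M$. Choose $\psi_0\in C_c^\infty(S)$ with $0\leq\psi_0\leq1$ and $\psi_0=1$ near $x$, and put $\psi:=\psi_0\circ\pi$. Let $\phi$ be a continuous, piecewise smooth function with compact support in $(0,R]$ such that $0\leq\phi(r)\leq(2r)^b$. Then $f:=\psi\,\phi(r)$ defines an element of $\Lip(X)$ supported in $T\setminus\Sigma_i$.

The length of $df$ on $M$ is at most its ambient length. Hence \eqref{gauss} gives, almost everywhere on $M$,
\[
|df|^2\leq\psi^2\phi'(r)^2+C_1\phi(r)^2,
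\]
where $C_1$ bounds the square of the ambient length of $d\psi$. (The corners of $\phi$ do not matter, because $d(\phi\circ r)$ vanishes almost everywhere on each level set of $r$ in $M$.) The absence of a mixed term is what allows the case $b=a-1$. By \eqref{agmon} there is a constant $K$, independent of $\phi$, such that
\begin{equation}\label{energy}
\|A(fv)\|^2\leq K+\int_M\psi^2\phi'^2|v|^2\dvol_g.
\end{equation}
Combining this with \eqref{Hb} we obtain
\begin{equation}\label{key}
\int_M\psi^2\big(a^2\kappa^2\phi^2-\phi'^2\big)|v|^2\dvol_g\leq K.
\end{equation}

For $0<2\varepsilon<\delta<R/2$ we choose
\[
\phi=\frac{\varrho^{b+1}}{\varrho(\delta)}\ \text{ on }[2\varepsilon,\delta],\qquad\phi=\varrho^b\ \text{ on }[\delta,R/2],
\]
with $\phi$ affine on $[\varepsilon,2\varepsilon]$ and on $[R/2,R]$, and zero elsewhere. We examine the four intervals in \eqref{key}.
\begin{itemize}
\item On $[\varepsilon,2\varepsilon]$ we have $|\phi'|\leq2^{b+1}r^b/\varrho(\delta)$. Since $r^bv$ is square integrable, the negative term on this interval tends to zero as $\varepsilon\to0$ with $\delta$ fixed.
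\item On $[2\varepsilon,\delta]$ we have $\phi'=(b+1)\kappa\phi$ and $b+1\leq a$. The integrand is nonnegative.
\item On $[\delta,R/2]$ we have $a^2\kappa^2\phi^2-\phi'^2=(a^2-b^2)\kappa^2\varrho^{2b}\geq c\,r^{2b-2}$, with $c>0$ independent of $\delta$.
\item The contribution of $[R/2,R]$ is finite and independent of $\varepsilon$ and $\delta$.
\end{itemize}
Letting first $\varepsilon\to0$ and then $\delta\to0$, we conclude that $r^{b-1}v$ is square integrable near $x$. Repeating the argument with $b-1,\dots,0$ in place of $b$, we find that $v/r$ is square integrable near $x$.

Shrink the tube once more so that $v/r$ is square integrable on it, and use \eqref{energy} with $b=0$. Take $\phi_\varepsilon=1$ on $[2\varepsilon,R/2]$, affine on $[\varepsilon,2\varepsilon]$ and on $[R/2,R]$, and zero elsewhere. Since $|\phi'_\varepsilon|\leq2/r$, the sections $\psi\phi_\varepsilon(r)v$ are bounded in $\HH$. As $\varepsilon\to0$ they converge in $L^2$ to $f_0v$, where $f_0\in\Lip(X)$ equals $1$ near $x$. By weak compactness $f_0v\in\HH$.
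\end{proof}

\begin{teo}\label{general}
Let $m\geq 1$ and let $A$ be admissible with property $(H_{2m-1})$. Then $(P-b)^m$ is essentially self-adjoint for every $b\in\mathbb R$, and its closure has discrete spectrum.
\end{teo}

\begin{proof}
By Prop.~\ref{crit} we must show that an $L^2$ solution of $P^mu=0$ vanishes. Such a solution is smooth by ellipticity. Put $u_j:=P^ju$. We prove by induction on $i$ that all the $u_j$ are regular on $X\setminus\Sigma_i$. For $i=0$ this set is $M$ and there is nothing to prove.

Assume the claim for $i$ and let $x\in\Sigma_i\setminus\Sigma_{i+1}$. Let $\chi\geq0$ be smooth, compactly supported in a tube at $x$, and equal to a positive constant near $x$. After scaling $\chi$ we have $|d(r\chi)|\leq1$. The support of $w=(r\chi-\varepsilon)_+$ does not meet $\Sigma_i$, so Prop.~\ref{interior} applies to it. Letting $\varepsilon\to0$ we see that $r^{2j}u_j$ is square integrable near $x$ for every $j$.

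Now apply Prop.~\ref{remove} with $v=u_j$ and exponent $2j$, successively for $j=m-1,\dots,0$. This is allowed because $2j\leq(2m-1)-1$, and because $Pu_j=u_{j+1}$ is either zero or regular at $x$ by the previous step. The induction on $i$ is complete.

Thus all the $u_j$ are regular on $X$. Prop.~\ref{parts} with $f=1$ gives $u_j\in\HH$ and
\[
\|u_j\|^2\leq\|Au_j\|^2=\langle u_{j+1},u_j\rangle.
\]
Since $u_m=0$, it follows that $u=0$.

For discreteness it suffices to show that the inclusion $\HH\hookrightarrow L^2$ is compact. Let $v_j\to0$ weakly in $\HH$, and let $\nu$ be any weak limit of a subsequence of the measures $|v_j|^2\dvol_g$ on the compact space $X$. By local elliptic estimates and Rellich's theorem, $\nu(M)=0$. If $x\in\Sigma_i\setminus\Sigma_{i+1}$, then by \eqref{Hb} the sections $v_j/r$ are bounded in $L^2(U\cap M)$ for some open neighbourhood $U$ of $x$. Hence $\nu(U\cap\{r<\varepsilon\})=O(\varepsilon^2)$ and $\nu(U\cap\Sigma_i)=0$. Countably many such sets cover $\sing(X)$. So $\nu=0$, and $v_j\to0$ in $L^2$.
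\end{proof}

\section{Applications to Hermitian complex spaces}

\subsection{Hodge, Hodge--Kodaira and Bochner Laplacians}

\begin{proof}[Proof of Theorem \ref{main} and of the first two points of Theorem \ref{bundles}]
The condition $|k-n|\geq s+2m$ says that $2m-1\leq|k-n|-s-1$. Apply Cor.~\ref{three} with $a=2m-1$, and then Theorem \ref{general}.
\end{proof}

The curvature assumption in the first point of Theorem \ref{bundles} holds whenever $E$ has bounded curvature, for instance when $E$ is the restriction of a holomorphic Hermitian bundle on $\CP^N$. For $p=n$ it holds for every Nakano semipositive bundle over $M$.

\begin{proof}[Proof of the third point of Theorem \ref{bundles}]
It remains to show that $\Delta_0$ is not essentially self-adjoint if $s=n-1$. Work in a chart in which $\sing(X)$ is a submanifold of dimension $n-1$. By prime avoidance there is a holomorphic germ $F$ which vanishes on $\sing(X)$ but not identically on any local component of $X$. Then $\sing(X)$ is locally a component of $X\cap F^{-1}(0)$. Choose a point $x$ of it which lies on no other component. In a neighbourhood $U$ of $x$, the function $\ell:=\log|F|$ is pluriharmonic on $U\cap M$. It is square integrable near $x$, as one sees by pulling back to a resolution of singularities.

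Let $\chi$ be a smooth ambient cut-off function with small support, equal to $1$ on a ball $B$ centred at $x$, and put $u:=\chi\ell\in L^2$. By the coarea formula, for a constant $c>0$,
\[
\int_{B\cap M}|d\ell|^2\dvol_g=c\int_{\C}\mathrm{vol}_{2n-2}\big(B\cap X\cap F^{-1}(\zeta)\big)\,\frac{i\,d\zeta\wedge d\overline\zeta}{|\zeta|^2}.
\]
The function $F$ is open on $X$, so for all small $\zeta$ the fibre meets the ball of half the radius. By Lelong's lower bound for the volume of analytic sets, the fibre volumes are then bounded from below. Hence $du\notin L^2$.

Let $w\in C_c^\infty(M)$ and write $d^c=i(\db-\partial)$. The form $(\Delta_0w)\dvol_g$ is a constant multiple of $d(d^cw\wedge\omega^{n-1})$. The difference
\[
\chi\,d(d^cw\wedge\omega^{n-1})-dd^c(\chi w\,\omega^{n-1})
\]
contains no second derivatives of $w$, and its coefficients are restrictions of smooth ambient forms. It is therefore bounded by $C(|w|+|dw|)$. Moreover $\int\ell\,dd^c(\chi w\,\omega^{n-1})=0$. Consequently
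\[
|\langle u,(\Delta_0+1)w\rangle|\leq C(\|w\|+\|dw\|).
\]
By the Riesz theorem there is $v\in W^{1,2}_0(M)$ with $(\Delta_0+1)(u-v)=0$. Since $dv\in L^2$ and $du\notin L^2$, we have $u-v\neq0$. We conclude by Prop.~\ref{crit}.
\end{proof}

\subsection{Some consequences}

\begin{cor}\label{harm}
Let $|k-n|\geq s+2$. If $u$ is a $k$-form with $u\in L^2$ and $\Delta_ku\in L^2$, then $du$ and $d^*u$ lie in $L^2$ and $\|du\|^2+\|d^*u\|^2=\langle\Delta_ku,u\rangle$. The $L^2$ solutions of $\Delta_ku=0$ are closed and coclosed, and they form a finite dimensional space.
\end{cor}

\begin{proof}
By Theorem \ref{main}, $u$ is a limit of compactly supported smooth forms in the graph norm of $\Delta_k$. The identity holds for these forms and for their differences, so it passes to the limit. The last assertion follows from the discreteness of the spectrum.
\end{proof}

The next corollary allows singular loci of any dimension; compare \cite{GL} and \cite{PS} for isolated singularities. The subscripts refer to the distributional extension and to the graph closure in $L^2$.

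\begin{cor}
If $k\leq n-s-2$ or $k\geq n+s+1$, then $d_{\max}=d_{\min}$ on $k$-forms, and $\db_{\max}=\db_{\min}$ on $(p,q)$-forms with $p+q=k$.
\end{cor}

\begin{proof}
Let $u$ lie in the domain of $d_{\max}$ and be orthogonal to $\Omega_c^k(M)$ for the graph inner product. Then $d^*du+u=0$ in the sense of distributions. It follows that $d^*u=0$, that $(\Delta_k+1)u=0$, and that $(\Delta_{k+1}+1)du=0$. One of $\Delta_k$ and $\Delta_{k+1}$ is essentially self-adjoint, so $u=0$ or $du=0$. In the second case $u=-d^*du=0$ as well. The proof for $\db$ is the same, using Theorem \ref{bundles}.
\end{proof}

Finally, in these degrees all smooth approximations of $X$ have the same limit. The following statement applies to resolutions, to smoothings, and to exhaustions with arbitrary boundary conditions. It covers both the heat and the wave operators, and it requires no control of the approximating metrics near the singular locus.

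\begin{cor}
Let $|k-n|\geq s+2$ and let $M_j$ be an increasing exhaustion of $M$ by open sets. Suppose that $M_j$ is embedded as an open subset in a Riemannian manifold $(N_j,g_j)$, and that $g_j\to g$ in $C^2$ on compact subsets of $M$. Let $H_j$ be any self-adjoint extension of the Hodge Laplacian on the $k$-forms of $N_j$, and let $H$ be the closure of $\Delta_k$. Then
\[
\langle\Phi(H_j)u,u\rangle_{L^2(N_j)}\longrightarrow\langle\Phi(H)u,u\rangle
\]
for every $u\in\Omega^k_c(M)$ and every bounded continuous function $\Phi$ on $\mathbb R$.
\end{cor}

\begin{proof}
Let $z\in\C\setminus\mathbb R$ and $\varepsilon>0$. By Theorem \ref{main} there is $w\in\Omega_c^k(M)$ with $\|(\Delta_k-z)w-u\|<\varepsilon$. For large $j$ the same inequality holds on $N_j$. So $(H_j-z)^{-1}u$ and $(H-z)^{-1}u$ both lie within $\varepsilon/|\mathrm{Im}\,z|$ of $w$ in their respective spaces. This proves that the Stieltjes transforms of the spectral measures of $u$ converge. Their total masses converge too, and hence the measures converge weakly.
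\end{proof}

\section{Projective cones and sharpness}

Let $c\geq1$. If $c\geq2$, let $Y\subset\CP^{N-1}$ be an abelian variety of dimension $c-1$ in a projectively normal embedding. If $c=1$, let $Y$ consist of two points. In both cases $Y$ carries nonzero holomorphic $p$-forms for all $0\leq p\leq c-1$. Let $K\subset\CP^N$ be the projective cone over $Y$, with vertex $0\in\C^N$. It has dimension $c$, its only singular point is the vertex, and it is irreducible and normal for $c\geq2$. Let $\pi_Y:\reg(K)\to Y$ be the projection.

\begin{prop}\label{cone}
If $0\leq k\leq2c$ and $|k-c|\leq2m-1$, then $\Delta_k^m$ is not essentially self-adjoint on $\reg(K)$.
\end{prop}

\begin{proof}
On $K\cap\C^N\setminus\{0\}$ put $t:=\log|z|^2$ and $\mu(t):=e^t/(1+e^t)$. Let $\xi=\sum z_j\partial/\partial z_j$ be the Euler field, so that $\partial t(\xi)=1$. The Fubini--Study form is
\[
\omega=i\partial\db\log(1+e^t)=\mu'\,i\partial t\wedge\db t+\mu\,\pi_Y^*\omega_Y,
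\]
where $\pi_Y^*\omega_Y=i\partial\db t$. Thus $\C\xi$ and $\ker\partial t$ are orthogonal. For $f=f(t)$ the form $i\partial\db f$ has eigenvalue $f''/\mu'$ on $\C\xi$ and $f'/\mu$ on $\ker\partial t$.

Let $Z_f$ be the $(1,0)$-field defined by $\iota_{Z_f}\omega=i\db f$. Then $Z_f=(f'/\mu')\xi$, and in particular $\xi=Z_\mu$. Since the metric is K\"ahler, $\nabla\xi$ is the endomorphism associated with $i\partial\db\mu$. It equals $\mu''/\mu'$ on $\C\xi$ and $\mu'/\mu$ on $\ker\partial t$. Moreover $\Delta=2\Box$, and every holomorphic form $\gamma$ satisfies
\begin{equation}\label{leib}
\Box(f\gamma)=(\Box f)\gamma-\nabla_{Z_f}\gamma=-\Big(\frac{f''}{\mu'}+(c-1)\frac{f'}{\mu}\Big)\gamma-\frac{f'}{\mu'}\nabla_\xi\gamma.
\end{equation}
We compute $\nabla_\xi\gamma$ from the Lie derivative, by the formula
\[
(\nabla_\xi\gamma)(V_1,\dots,V_p)=(\mathcal L_\xi\gamma)(V_1,\dots,V_p)-\sum_j\gamma(V_1,\dots,\nabla_{V_j}\xi,\dots,V_p).
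\]

\emph{The case $k<c$.} Put $e:=c-k$, so that $1\leq e\leq2m-1$. Let $\alpha$ be the pull-back of a nonzero holomorphic $k$-form on $Y$. Since $\iota_\xi\alpha=0$ and $\mathcal L_\xi\alpha=0$, we have $\nabla_\xi\alpha=-k(\mu'/\mu)\alpha$. From \eqref{leib} and the expression for $\omega$ we get
\[
\Box(f\alpha)=-\Big(\frac{f''}{\mu'}+(e-1)\frac{f'}{\mu}\Big)\alpha,\qquad
\|f\alpha\|^2=\mathrm{const}\int_{\mathbb R}|f|^2\mu'\mu^{e-1}\,dt.
\]
These are also the formulas for $\Box f$ and $\|f\|^2$ when $f$ is regarded as a radial function on $\C^e\subset\CP^e$.

Let $f$ be the fundamental solution of $(\Delta_0+1)^m$ on $\CP^e$ with pole at the origin. It is radial and smooth away from the pole. It lies in $L^2$ by elliptic regularity, because $2m>e$ implies that the Dirac measure belongs to $H^{-2m}(\CP^e)$. Near the hyperplane at infinity $f$ is a smooth even function of the distance to that hyperplane, hence a smooth function of $1-\mu$. So $f\alpha$ is smooth on all of $\reg(K)$. It is a nonzero $L^2$ solution of $(\Delta_k+1)^mu=0$, and Prop.~\ref{crit} applies.

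\emph{The case $k>c$} follows by applying the Hodge star operator.

\emph{The case $k=c$.} Let $\alpha$ be the pull-back of a nowhere vanishing holomorphic $(c-1)$-form on $Y$, and let $z_1$ be a coordinate which is not identically zero on $K$. Put $\beta:=dz_1\wedge\alpha=z_1\,\partial t\wedge\alpha$. We have $\mathcal L_\xi\beta=\beta$ and $\mu''/\mu'=1-2\mu$. Therefore
\[
\nabla_\xi\beta=\Big(2\mu-(c-1)\frac{\mu'}{\mu}\Big)\beta,\qquad
\Box(t\beta)=-\frac{2\mu}{\mu'}\,\beta=-2(1+|z|^2)\beta.
\]
The push-forward of the measure $|\beta|^2\dvol_g$ under $t$ is a positive multiple of $\exp(t)\,dt$. Hence $t\beta$ and $\Delta_c(t\beta)$ are square integrable near the vertex. On the other hand $|d(t\beta)|^2=|\beta|^2/\mu'$ is not integrable there, because $\mu'\sim\exp(t)$ as $t\to-\infty$.

Multiplying $t\beta$ by a cut-off function equal to $1$ near the vertex, we obtain a form $u$ with $u,\Delta_cu\in L^2$ and $du\notin L^2$. By the argument of Cor.~\ref{harm}, $\Delta_c$ is not essentially self-adjoint. So $(\Delta_c+1)v=0$ has a nonzero $L^2$ solution, which also solves $(\Delta_c+1)^mv=0$.
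\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Take $c=n-s$ and let $X=K\times\CP^s$ in the Segre embedding. The Fubini--Study metric restricts to the product metric, and $\sing(X)=\{0\}\times\CP^s$. By Theorem \ref{main} we only have to consider $|k-n|\leq s+2m-1$. Such a degree can be written as $k=k_0+k_1$ with
\[
0\leq k_0\leq2c,\qquad|k_0-c|\leq2m-1,\qquad0\leq k_1\leq2s.
\]
Let $\gamma\neq0$ be an eigenform of degree $k_1$ on $\CP^s$, with eigenvalue $\lambda\geq0$. By Prop.~\ref{cone} and Prop.~\ref{crit} there is a nonzero $L^2$ form $u$ of degree $k_0$ on $\reg(K)$ with $(\Delta_{k_0}+\lambda+1)^mu=0$. Then $u\wedge\gamma$ is a nonzero $L^2$ form on $\reg(X)$ annihilated by $(\Delta_k+1)^m$, and Prop.~\ref{crit} completes the proof.
\end{proof}

\begin{rem}\label{both}
Let $s\leq n-2$, and let $X$ be the union of two linear subspaces of dimension $n$ meeting along a $\CP^s$. The curvature of $\reg(X)$ is bounded. By the Weitzenb\"ock formula and the second point of Theorem \ref{bundles}, $\Delta_k$ is essentially self-adjoint in every degree. Together with Theorem \ref{sharp}, this shows that both behaviours occur in each degree with $|k-n|\leq s+1$.
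\end{rem}

\end{document}
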